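\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\Bc}{\overline{\mathbb B}}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\KI}{\mathrm{K_{IC_1}}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\VolB}{Vol\mathbb B}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\title{Noncollapsed $\Ric_2$-Limit Spaces are Manifolds\\ in Higher Dimensions}
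\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a noncollapsed Gromov-Hausdorff limit of $n$-manifolds, $n\geq5$, with a uniform lower bound on the intermediate Ricci curvature $\Ric_2$ is a topological manifold. In the compact case the approximating manifolds are eventually homeomorphic to it. The hypothesis is weaker than both a lower sectional curvature bound and a lower bound on $\KI$. We also prove uniform local contractibility and finiteness of homeomorphism types, and show that a complete manifold of dimension $n\geq4$ with $\Ric_2\geq0$ whose volume grows faster than $r^{n-1}$ is diffeomorphic to $\R^n$. The main tool is an explicit barrier for mean curvature flow in higher codimension, built from the linear heat equation.
\end{abstract}

\section{Introduction}

Which lower curvature bounds prevent a noncollapsing sequence of Riemannian manifolds from developing topological singularities? A lower Ricci bound does so in dimension three \cite{Sim12,ST21,Hoc19}. It does not in higher dimensions, since the Eguchi-Hanson metric can be scaled down to converge to the cone over $\R P^3$.

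In general dimension there are two established answers, with unrelated proofs. The first is a lower bound on the sectional curvature, where Perelman's stability theorem applies \cite{Kap07}. The second is a lower bound on $\KI$, the curvature whose positivity defines the PIC1 condition. Here the limit can be smoothed by Ricci flow. Building on \cite{BCRW19,Lai19,Hoc19}, McLeod and Topping \cite{MT20} showed that it is globally homeomorphic to a smooth manifold.

For $n\geq4$ neither of these hypotheses implies the other, but they have an elementary common consequence. We write $\Ric_2\geq-\al_0$ if
\[
\Rm(e_0,e_1,e_0,e_1)+\Rm(e_0,e_2,e_0,e_2)\geq-\al_0
\qquad\text{for all orthonormal }e_0,e_1,e_2 .
\]
In dimension three this is a lower Ricci bound. Neither of the methods above applies under this condition. There is no Toponogov theorem, and Ricci flow can take even a metric of positive sectional curvature to one with some negative Ricci curvature \cite{BW07}. We show that the condition nevertheless suffices. Throughout, Riemannian manifolds are smooth, connected, complete and without boundary.

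\begin{theorem}[\textbf{$\Ric_2$-limit spaces are manifolds}]\label{main}
Let $\al_0,v_0>0$. Suppose that $(M_i,g_i,x_i)$ are pointed Riemannian $n$-manifolds with $\Ric_2\geq-\al_0$ and $\VolB(x_i,1)\geq v_0$, converging in the pointed Gromov-Hausdorff sense to a complete space $(X,d,x_\infty)$.
\begin{enumerate}
\item If $n\geq5$, then $X$ is a topological $n$-manifold without boundary. If moreover $X$ is compact, then for all large $i$ there is a homeomorphism $M_i\to X$ that is an $\ep_i$-Gromov-Hausdorff approximation, where $\ep_i\to0$.
\item If $n=4$, then $X$ is a homology $4$-manifold and $X\times\R$ is a topological $5$-manifold.
\end{enumerate}
\end{theorem}

\noindent
The first step is an estimate for a single manifold. For $n=3$ it is due to Zhu \cite{Zhu93}.

\begin{theorem}[\textbf{Uniform local contractibility}]\label{contract}
Given $n\geq3$ and $\al_0,v_0>0$, there exist $C\geq1$ and $r_0>0$ with the following property. If $M^n$ satisfies $\Ric_2\geq-\al_0$ and $\VolB(x,1)\geq v_0$, then $\B(x,r)$ is contractible within $\B(x,Cr)$ for every $r\leq r_0$.
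\end{theorem}

\noindent
The Eguchi-Hanson example shows that $\Ric_2$ cannot be replaced here by $\Ric_3$ (see Section \ref{review} for the definition). As a consequence of the two theorems, the finiteness theorem of Grove, Petersen and Wu \cite{GPW90} extends from sectional curvature to $\Ric_2$.

\begin{corollary}[\textbf{Finiteness}]\label{finite}
Let $n\geq4$ and $\al_0,v_0,D>0$. The closed $n$-manifolds with $\Ric_2\geq-\al_0$, volume at least $v_0$ and diameter at most $D$ fall into finitely many homeomorphism types, and into finitely many diffeomorphism types if $n\geq5$.
\end{corollary}

\noindent
The method also works at large scales, where it does not need maximal volume growth.

\begin{theorem}[\textbf{Open manifolds}]\label{open}
Let $M^n$, $n\geq4$, satisfy $\Ric_2\geq0$, and let $x\in M$. Suppose that either
\begin{enumerate}
\item[(a)] $\limsup_{r\to\infty}r^{1-n}\VolB(x,r)=\infty$, or
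\item[(b)] $M$ is simply connected and $\limsup_{r\to\infty}r^{2-n}\VolB(x,r)=\infty$.
\end{enumerate}
Then $M$ is diffeomorphic to $\R^n$.
\end{theorem}

\noindent
Both growth conditions are sharp, by the examples $S^1\times\R^{n-1}$ and $S^2\times\R^{n-2}$. Topping has conjectured that every open PIC1 manifold is diffeomorphic to $\R^n$ \cite{Top23}. He and Lee \cite{HL21} obtained this conclusion for weakly PIC1 manifolds with $\VolB(x,r)\geq cr^n$. Theorem \ref{open} weakens both of their hypotheses.

\begin{remark}
We do not prove that $X$ itself is a manifold when $n=4$, and Topping's conjecture is not settled here for slower volume growth. Our homeomorphisms carry no H\"older estimate, unlike those obtained under the stronger hypothesis of \cite{MT20}.
\end{remark}

The link between $\Ric_k$, partially convex functions and Morse indices goes back to Sha, Wu and Shen \cite{Sha86,Wu87,She93}. In particular, Shen showed that an open manifold with $\Ric_k>0$ and a proper Busemann function has the homotopy type of a complex of dimension at most $k-1$. More recently, Reiser and Zarei \cite{RZ26} have studied local topology under lower $\Ric_k$ bounds using partially concave functions. The local statements of Section \ref{smooth} belong to the same circle of ideas and may overlap with theirs, but our proofs do not use that work. Manifold recognition theorems were applied to three-dimensional spaces with lower Ricci bounds by Bru\`e, Pigati and Semola \cite{BPS24}.

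Our approach is to keep the metric fixed and let a subset move instead. In Section \ref{estimates} we show that, under a lower $\Ric_k$ bound, an infimal convolution turns a positive solution of the heat equation into a supersolution of the level set equation of Ambrosio and Soner \cite{AS96} for $k$-dimensional mean curvature flow. This leads to the \emph{Clearing-Out Lemma} \ref{COL}, a topological counterpart of Brakke's lemma of that name \cite{Bra78}. It says that a set of small $k$-dimensional content can be swept away, leaving behind only a complex of dimension $k-1$. The idea of reading off topology from the space-time track of a flow is borrowed from White \cite{Whi95}.

The case $k=2$ gives Theorems \ref{contract} and \ref{open} in Section \ref{smooth}. In Section \ref{limits} we use the case $k=n-2$ to push discs in $X$ off any compact set of Minkowski dimension less than $n-2$. We also show that every disc can be perturbed to have Minkowski dimension less than $3$. For $n\geq5$ these two facts give the disjoint discs property, and Theorem \ref{main} follows from the work of Edwards and Quinn. The results that we quote are collected in Appendix \ref{app}.

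\section{A brief review of intermediate Ricci curvature}\label{review}

Let $1\leq k\leq n-1$ and $\ka\geq0$. We write $\Ric_k\geq-k\ka$ if
\[
\sum_{a=1}^k\Rm(e_0,e_a,e_0,e_a)\geq-k\ka
\qquad\text{for all orthonormal }e_0,\ldots,e_k .
\]
For $k=1$ this is a sectional curvature bound, and for $k=n-1$ it is a Ricci bound. Averaging over subsets of a frame shows that $\Ric_k\geq-k\ka$ implies $\Ric_j\geq-j\ka$ for $j\geq k$. In particular $\Ric\geq-(n-1)\ka$, so the Bishop-Gromov inequality is available.

The complex plane spanned by $e_0$ and $e_1+ie_2$ is one of the degenerate planes on which $\KI$ is defined. Its complex sectional curvature is the average of the sectional curvatures of $e_0\wedge e_1$ and $e_0\wedge e_2$. Thus $\KI\geq-\ka$ implies $\Ric_2\geq-2\ka$.

The condition $\Ric_k\geq-k\ka$ only controls $k$-planes orthogonal to $e_0$, and we will need to know what is lost on other planes. For a subspace $P$ of a tangent space, $\tr_P$ denotes the trace over $P$ and $v^P$ the orthogonal projection of $v$ to $P$.

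\begin{lemma}\label{tilt}
Suppose that at some point $\Ric_k\geq-k\ka$ and all sectional curvatures are at most $S$. Then for every vector $v$ and every $k$-plane $P$ at that point,
\[
\tr_P\Rm(\cdot,v,\cdot,v)\geq-k\ka|v|^2-S|v^P|^2 .
\]
\end{lemma}

\begin{proof}
Assume $|v|=1$. Choose an orthonormal basis $e_1,\ldots,e_k$ of $P$ with $e_2,\ldots,e_k\perp v$. Write $e_1=\sin\theta\,v+\cos\theta\,e$, where $e$ is a unit vector orthogonal to $v,e_2,\ldots,e_k$. Then $|v^P|^2=\sin^2\theta$. The trace over $P$ equals the trace over the span of $e,e_2,\ldots,e_k$, minus $\sin^2\theta\,\Rm(e,v,e,v)$.
\end{proof}

\noindent
The upper bound $S$ will only be used qualitatively, on compact sets.

\section{Heat Flow and Barrier Estimates}\label{estimates}

Let $p_s(x,y)$ be the heat kernel of $M$. For a nonempty closed set $Z\subset M$ and $\ep>0$, define
\[
h_Z(x,t):=\int_Mp_{t-\ep^2}(x,y)\,e^{-d(y,Z)^2/4\ep^2}\,dy,\qquad t>\ep^2,
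\]
and extend $h_Z$ continuously to $t=\ep^2$. Then $0<h_Z\leq1$ and $h_{Z\cup Z'}\leq h_Z+h_{Z'}$.

\begin{lemma}\label{heat}
Suppose that $\Ric\geq-(n-1)\ka$, $2\ep^2\leq T$ and $\ka T\leq1$. There is $C=C(n)$ such that, for all $t\in[\ep^2,T]$,
\begin{equation}\label{tail}
h_Z(x,t)\leq Ce^{-d(x,Z)^2/24T}
\qquad\text{and}\qquad
1-h_Z(x,t)\leq Ce^{-d(x,M\setminus Z)^2/6T}.
\end{equation}
If $Z$ is covered by closed balls $\Bc(z_a,\ep)$, then throughout $M$,
\begin{equation}\label{size}
h_Z(\cdot,T)\leq C\sum_a\frac{\ep^n}{\VolB(z_a,\sqrt T)} .
\end{equation}
\end{lemma}

\begin{proof}
For the first estimate, split the integral at $d(x,y)=\frac12d(x,Z)$. On the inner region the initial data is at most $e^{-d(x,Z)^2/16\ep^2}$, and on the outer region we use \eqref{LYtail}. The second estimate follows from \eqref{LYtail}, because $p_s(x,\cdot)$ has unit mass and the initial data equals $1$ on $Z$.

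For \eqref{size}, put $s=T-\ep^2\geq T/2$ and $d_a=d(\cdot,z_a)$. Since $\ep\leq\sqrt s$ and $\ka\ep^2\leq1$, Bishop-Gromov gives $\VolB(z_a,\sqrt T)\leq Ce^{Cd_a(y)/\ep}\VolB(y,\sqrt s)$. By \eqref{LY},
\[
h_Z(x,T)\leq\sum_a\frac{C}{\VolB(z_a,\sqrt T)}\int_M\exp\Big(\frac{Cd_a}{\ep}-\frac{(d_a-\ep)_+^2}{4\ep^2}\Big)\,dy .
\]
Each integral is at most $C\ep^n$ by volume comparison.
\end{proof}

The next lemma is the only place where we need more than a Ricci bound. It substitutes for Hamilton's matrix Harnack inequality \cite{Ham93}, which requires nonnegative sectional curvature and parallel Ricci curvature. An \emph{upper barrier} for a function $U$ at a point is a smooth function $\varphi\geq U$, defined near that point, that agrees with $U$ at the point.

\begin{lemma}[Barrier lemma]\label{barrier}
Suppose that $\Ric_k\geq-k\ka$. Let $I\subset(0,\infty)$ be an open interval, and let $u>0$ solve $\partial_tu=\Delta u$ on $M\times I$, with $\sup\log u-\inf\log u\leq\Lambda<\infty$. Define
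\[
U(x,t):=\inf_{y\in M}\Big[\log u(y,t)+\frac{d(x,y)^2}{4t}\Big]+\frac{n-k}2\log t .
\]
Then for each compact $Q\subset M\times I$ there is $A>0$ such that $U$ has an upper barrier $\varphi$ at each point of $Q$ satisfying, at that point,
\begin{equation}\label{super}
\partial_t\varphi-\tr_P\Hess\varphi\geq-2(n-1)\ka\Lambda-A|(\nabla\varphi)^P|^2
\qquad\text{for every $k$-plane }P .
\end{equation}
These barriers are defined on neighbourhoods of uniform size and have uniformly bounded $C^2$ norms.
\end{lemma}

\begin{proof}
Put $f=\log u$, so that $\partial_tf=\Delta f+|\nabla f|^2$. Fix $(x,t)\in Q$. The infimum is attained at some $y$, and comparison with the choice $y=x$ shows that $\ell:=d(x,y)$ satisfies
\begin{equation}\label{range}
\ell^2\leq4t\Lambda .
\end{equation}
Let $\ga:[0,1]\to M$ be a minimising geodesic from $x$ to $y$. Extend each $\xi\in T_xM$ to a parallel field $\xi(s)$ along $\ga$, and define quadratic forms on $T_xM$ by
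\[
H(\xi,\xi):=\Hess f(\xi(1),\xi(1)),\qquad
\cR_s(\xi,\xi):=\Rm(\xi(s),\ga'(s),\xi(s),\ga'(s)).
\]

The path $\ga$ minimises $f(c(1),t)+\frac1{4t}\int_0^1|c'|^2$ among paths $c$ starting at $x$. Apply the first and second variation formulae to the paths $s\mapsto\exp_{\ga(s)}(s\,\xi(s))$. This gives
\begin{equation}\label{minimality}
\nabla f(y)=-\frac{\ga'(1)}{2t},\qquad
H+\frac1{2t}\Big(g-\int_0^1s^2\cR_s\,ds\Big)\geq0 .
\end{equation}

Next use the paths $c_\xi(s):=\exp_{\ga(s)}\xi(s)$ to define, for small $\xi$ and for $t'$ near $t$,
\[
\varphi(\exp_x\xi,t'):=f(c_\xi(1),t')+\frac1{4t'}\int_0^1|c_\xi'|^2\,ds+\frac{n-k}2\log t' .
\]
This is an upper barrier for $U$ at $(x,t)$. It depends smoothly on $\ga'(0)$, which by \eqref{range} ranges over a relatively compact subset of $TM$. This gives the asserted uniformity. At $(x,t)$, the variation formulae and the first part of \eqref{minimality} give
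\[
\nabla\varphi=-\frac{\ga'(0)}{2t},\qquad
\Hess\varphi=H-\frac1{2t}\int_0^1\cR_s\,ds,
\]
and
\[
\partial_t\varphi=\Delta f+|\nabla f|^2-\frac{\ell^2}{4t^2}+\frac{n-k}{2t}=\tr H+\frac{n-k}{2t}.
\]
Tracing the second part of \eqref{minimality} over $P^\perp$, we obtain
\begin{align*}
\partial_t\varphi-\tr_P\Hess\varphi
&=\tr_{P^\perp}H+\frac{n-k}{2t}+\frac1{2t}\int_0^1\tr_P\cR_s\,ds\\
&\geq\frac1{2t}\int_0^1\big[s^2\tr\cR_s+(1-s^2)\tr_P\cR_s\big]\,ds .
\end{align*}
Here $\tr\cR_s=\Ric(\ga',\ga')\geq-(n-1)\ka\ell^2$. Let $S>0$ bound the sectional curvature on a compact set containing all the geodesics $\ga$ that arise from points of $Q$. By Lemma \ref{tilt},
\[
\tr_P\cR_s\geq-k\ka\ell^2-4t^2S|(\nabla\varphi)^P|^2 .
\]
Together with \eqref{range}, this proves \eqref{super} with $A=2S\max_Qt$.
\end{proof}

\section{The Clearing-Out Lemma}

We say that a map \emph{factors through} a space $\Gamma$ if it is homotopic to a composition of a map into $\Gamma$ with a map out of $\Gamma$.

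\begin{lemma}[\textbf{Clearing-Out Lemma}]\label{COL}
Suppose that $M^n$ satisfies $\Ric_k\geq-k\ka$. Let $0<2\ep^2\leq T$, put $\la:=(T/\ep^2)^{(n-k)/2}$, and assume that
\begin{equation}\label{small}
4n\ka T\log(21\la)\leq1 .
\end{equation}
Let $K\subset M$ be closed and nonempty, and define
\[
\cC:=\big\{(x,t)\in M\times[\ep^2,T]\ :\ \la h_K(x,t)\leq\tfrac1{20}\big\}.
\]
\begin{enumerate}
\item Suppose that $K$ is compact and $M\times\{T\}\subset\cC$. If $\Omega\supset K$ is open and $(M\setminus\Omega)\times[\ep^2,T]\subset\cC$, then the inclusion $K\to\Omega$ factors through a finite CW complex of dimension at most $k-1$.
\item Suppose in addition that $k=2$, $n\geq4$ and $M$ is simply connected. Then $K$ lies in the interior of a smoothly embedded closed $n$-ball.
\item Suppose instead that $M\setminus K$ is bounded. Let $1\leq j\leq n-k$, and let $c:D^j\to M$ be a continuous map of the closed $j$-disc with
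\[
c(\partial D^j)\times[\ep^2,T]\subset\cC\qquad\text{and}\qquad c(D^j)\times\{T\}\subset\cC .
\]
Then $c|_{\partial D^j}$ extends to a continuous map $D^j\to M\setminus K$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a strict supersolution.} Let $u=h_K+\frac1{20\la}$, for which we can take $\Lambda=\log(21\la)$. On $M\times[\ep^2,\infty)$ define the continuous function
\[
V(x,t):=\inf_{y\in M}\Big[\log u(y,t)+\frac{d(x,y)^2}{4t}\Big]+\frac{n-k}2\log\frac t{\ep^2}+1+\frac tT .
\]
If $x\in K$, then $d(y,K)\leq d(x,y)$ for all $y$, so $V(x,\ep^2)\geq1$. Taking $y=x$ shows that $V\leq\log(\la h_K+\frac1{20})+2$ for $t\leq T$. Hence
\[
V\leq2-\log10<-\tfrac14\qquad\text{on }\cC .
\]

By \eqref{tail}, $h_K$ tends to $0$ at spatial infinity if $K$ is compact, and to $1$ if $M\setminus K$ is bounded, uniformly for $t\leq T$. In view of \eqref{range}, there is therefore a compact $L\subset M$ such that on $(M\setminus L)\times[\ep^2,T]$ we have $V<-\frac14$ in the first case, and $V\geq1-\log2>\frac14$ in the second. By continuity we can fix $t_1\in(\ep^2,T)$ with $V(\cdot,t_1)>\frac14$ on $K$.

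Apply Lemma \ref{barrier} on a compact neighbourhood $Q$ of $L\times[t_1,T]$ in $M\times(\ep^2,\infty)$. By \eqref{small}, $V$ has upper barriers on $Q$ with
\[
\partial_t\varphi-\tr_P\Hess\varphi\geq\frac1{2T}-A|(\nabla\varphi)^P|^2 .
\]
The function $W:=(1-e^{-AV})/A$ has the same sign as $V$. Its upper barriers $\psi=(1-e^{-A\varphi})/A$ satisfy
\begin{equation}\label{linear}
\partial_t\psi-\tr_P\Hess\psi
=e^{-A\varphi}\big(\partial_t\varphi-\tr_P\Hess\varphi+A|(\nabla\varphi)^P|^2\big)\geq2\sigma
\end{equation}
for every $k$-plane $P$, where $\sigma>0$ is a constant.

\medskip
\emph{Step 2: smoothing.} Following Greene and Wu \cite{GW79}, let $W_\delta(x,t)$ be the average of $W(\exp_x(\delta\xi),t+\delta s)$ against a fixed smooth, radial, compactly supported probability density on $T_xM\times\R$. On a slightly smaller neighbourhood of $L\times[t_1,T]$, the functions $W_\delta$ are smooth for small $\delta$ and converge uniformly to $W$.

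In a local orthonormal frame, $W_\delta$ is an average of functions $W\circ\Phi$, where the maps $\Phi$ converge to the identity in $C^2$ as $\delta\to0$. Each $W\circ\Phi$ has the uniformly $C^2$ upper barriers $\psi\circ\Phi$, and so is semiconcave. For small $\delta$ these barriers satisfy \eqref{linear} with $\sigma$ in place of $2\sigma$. A semiconcave function is twice differentiable almost everywhere, and the singular part of its Hessian is nonpositive. Hence, for every smooth local field $P$ of $k$-planes, $(\partial_t-\tr_P\Hess)(W\circ\Phi)\geq\sigma$ as distributions. This inequality is linear, so it passes to $W_\delta$.

Fix $\delta$ small, and interpolate outside $L$ between $W_\delta$ and the constant $\pm1$ of the same sign. We obtain a smooth function $w$ on $M\times[t_1,T]$, with compact zero set $\Sigma$, such that
\begin{equation}\label{wprops}
\begin{gathered}
w>0\ \text{ on }K\times\{t_1\},\qquad w<0\ \text{ on }\cC\cap\{t\geq t_1\},\\
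\partial_tw>\tr_P\Hess w\ \text{ on }\Sigma\text{, for every $k$-plane }P .
\end{gathered}
\end{equation}
These properties survive small $C^2$ perturbations. After adding a small constant, $0$ is a regular value of $w$, $w(\cdot,t_1)$ and $w(\cdot,T)$. After composing with a diffeomorphism $(x,t)\mapsto(x,t+\eta(x,t))$, with $\eta$ small and compactly supported in $M\times(t_1,T)$, the function $t|_\Sigma$ is Morse with distinct critical values.

\medskip
\emph{Step 3: Morse theory.} Let $E=\{w\geq0\}$ and $F=\{w\leq0\}$, with time slices $E_t,F_t\subset M$. At a critical point of $t|_\Sigma$ we have $\nabla w=0$ and $\partial_tw\neq0$. Nearby, $\Sigma$ is a graph $t=\theta(x)$, and at the point itself $\Hess\theta=-\Hess w/\partial_tw$.

Call the critical point \emph{shrinking} if $\partial_tw<0$. Near such a point $E=\{t\leq\theta\}$ and $F=\{t\geq\theta\}$. By \eqref{wprops}, $\Hess w$ has negative trace on every $k$-plane there. Thus
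\begin{equation}\label{index}
\begin{gathered}
\text{at a shrinking critical point, $\Hess w$ and $\Hess\theta$}\\
\text{have at most $k-1$ positive eigenvalues.}
\end{gathered}
\end{equation}
We apply Lemma \ref{morse} to the function $-t$ on $E$, or to the function $t$ on $F$. In both cases the gradient points inwards exactly at the shrinking critical points.

In part 1, $E$ is compact and $E_T$ is empty. By \eqref{index}, $E$ has the homotopy type of a finite complex of dimension at most $k-1$. Since $K\times\{t_1\}\subset E\subset\Omega\times[t_1,T]$, the inclusion $K\to\Omega$ factors through $E$.

In part 3, $F$ is compact. By \eqref{index}, it is obtained up to homotopy from $F_{t_1}\times\{t_1\}$ by attaching cells of dimension at least $n-k+1>j$. The maps $c|_{\partial D^j}\times[t_1,T]$ and $c\times\{T\}$ together form a $j$-disc in $F$ whose boundary lies at time $t_1$. This disc can therefore be deformed, relative to its boundary, into $F_{t_1}\times\{t_1\}$. Since $F_{t_1}\subset M\setminus K$, part 3 follows.

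\medskip
\emph{Step 4: proof of part 2.} Call a compact set \emph{engulfed} if it lies in the interior of a smoothly embedded closed ball. This property passes to compact subsets and is invariant under ambient isotopy. The empty set $E_T$ is engulfed. We follow $E_t$ backwards in time to show that $E_{t_1}\supset K$ is engulfed too.

Between critical times, $E_t$ changes by ambient isotopy. Let $(p,\tau)$ be a critical point, and put $w_\tau=w(\cdot,\tau)$ and $b=\partial_tw(p,\tau)$. For small $s\neq0$, consider the convex combinations of $w(\cdot,\tau+s)$ and $w_\tau+bs$. Each has a single critical point near $p$, with critical value $bs+O(s^2)\neq0$, and so each has $0$ as a regular value. Hence $E_{\tau+s}$ is ambient isotopic to $\{w_\tau\geq-bs\}$.

Let $s>0$. If $b>0$, it follows that $E_{\tau-s}$ is isotopic to a subset of $E_{\tau+s}$. If $b<0$, then by \eqref{index} it is isotopic to $E_{\tau+s}$ with a handle of index $0$ or $1$ attached. It can then be isotoped into any neighbourhood of $E_{\tau+s}\cup\beta$, where $\beta$ is the core of the handle. So it remains to engulf $E_{\tau+s}\cup\beta$, given a ball $B$ containing $E_{\tau+s}$ in its interior.

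Choose a slightly smaller concentric ball $B'$ that still contains $E_{\tau+s}$ in its interior, with $\partial B'$ transverse to $\beta$. The manifold $M\setminus\operatorname{int}B'$ is connected and simply connected. The part of $\beta$ lying in it is a point, or a finite union of disjoint arcs with endpoints on $\partial B'$. It is therefore homotopic, relative to the endpoints, into $\operatorname{int}B\setminus\operatorname{int}B'$. Since $n\geq4$, general position turns this homotopy into an isotopy, which extends to an ambient isotopy fixing $B'$. The preimage of $B$ under the resulting diffeomorphism engulfs $E_{\tau+s}\cup\beta$.
\end{proof}

\section{Local Contractibility and Open Manifolds}\label{smooth}

By scaling up the metric and using Bishop-Gromov to adjust $v_0$, we may take $\al_0=2$ in Theorems \ref{main} and \ref{contract}. We first clear out a single ball.

\begin{proposition}\label{ball}
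Given $n$, $1\leq k\leq n-1$ and $v_0>0$, there exist $C_1>1$ and $r_1\in(0,1]$ with the following property. If $\Ric_k\geq-k$, $\VolB(x,1)\geq v_0$ and $r\leq r_1$, then the inclusion $\Bc(x,r)\to\B(x,C_1r)$ factors through a finite complex of dimension at most $k-1$.
\end{proposition}

\begin{proof}
Take $K=\Bc(x,r)$, $\ep=r$ and $T=L^2r^2$ with $L\geq2$, so that $\la=L^{n-k}$. If $Lr\leq1$, then $\VolB(x,Lr)\geq c(n)v_0(Lr)^n$, and \eqref{size} gives
\[
\la h_K(\cdot,T)\leq C(n)v_0^{-1}L^{-k}.
\]
Fix $L$ so that the right-hand side is at most $\frac1{20}$. Then fix $r_1\leq1/L$ so that \eqref{small} holds with $\ka=1$ for $r\leq r_1$. By \eqref{tail}, we have $\la h_K\leq\frac1{20}$ outside $\B(x,C_1r)$ for all $t\in[\ep^2,T]$, where $C_1$ depends only on $n$ and $L$. Now apply part 1 of Lemma \ref{COL}.
\end{proof}

For $k=2$ the complex is a graph, whose components have free fundamental groups. We play this off against Anderson's counting argument \cite{And90}.

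\begin{proof}[Proof of Theorem \ref{contract}]
Let $r\leq r_1$, let $N$ be a positive integer, and put $\delta=\frac1{12N}$. Let $G$ be the image of $\pi_1(\B(x,\delta r),x)$ in $\pi_1(\B(x,r),x)$. By subdividing loops, we see that $G$ is generated by loops of length at most $3\delta r$.

Suppose that $G$ is infinite. Then the words of length at most $N$ in these generators represent at least $N$ distinct elements. Each of them moves a lift $\tilde x$ of $x$, in the universal cover of $\B(x,r)$, by at most $r/4$. Every point of $\B(x,r/4)$ thus has at least $N$ preimages in $\B(\tilde x,r/2)$. That ball is relatively compact in the cover, so volume comparison gives
\[
Nc(n)v_0r^n\leq N\VolB(x,r/4)\leq\VolB(\tilde x,r/2)\leq C(n)r^n .
\]
Fix $N=N(n,v_0)$ so large that this is false. Then $G$ is finite.

By Proposition \ref{ball}, the inclusion $\B(x,r)\to\B(x,C_1r)$ factors through a graph $\Gamma$, which we may take to be connected. The finite group $G$ has trivial image in the free group $\pi_1(\Gamma)$. The map $\B(x,\delta r)\to\Gamma$ therefore lifts to the universal cover of $\Gamma$, which is a tree. Hence $\B(x,\delta r)$ is contractible within $\B(x,C_1r)$. We take $C=C_1/\delta$ and $r_0=\delta r_1$.
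\end{proof}

\begin{proof}[Proof of Theorem \ref{open}]
Let $K=\Bc(x,R)$ for any $R>0$. Take $k=2$, $\ka=0$ and $\ep=R$. By \eqref{size},
\[
\la h_K(\cdot,T)\leq CR^2\,\frac{T^{(n-2)/2}}{\VolB(x,\sqrt T)} .
\]
Under either hypothesis, this is at most $\frac1{20}$ for some $T\geq2R^2$. Thus part 1 of Lemma \ref{COL} applies with $\Omega=M$.

In case (a), we claim that $M$ is simply connected. If a nonzero power of a loop is null-homotopic, then the homotopy takes place in some such $K$. Since $K\to M$ factors through a graph, the loop itself is null-homotopic. So $\pi_1(M)$ is torsion-free. If a loop at $x$ of length $\ell$ had infinite order, then counting preimages in the universal cover as above would give $\lfloor r/\ell\rfloor\VolB(x,r)\leq C(n)r^n$ for all $r$. This contradicts (a), and the claim follows.

In both cases, part 2 of Lemma \ref{COL} now shows that every compact set lies in the interior of a smooth closed ball. So $M$ is exhausted by smooth closed balls $B_m\subset\operatorname{int}B_{m+1}$. By the disc theorem of Palais and Cerf, each $B_{m+1}\setminus\operatorname{int}B_m$ is diffeomorphic to $S^{n-1}\times[0,1]$. Hence $M$ is $B_1$ with an open collar attached, which is diffeomorphic to $\R^n$.
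\end{proof}

\section{Discs in Limit Spaces}\label{limits}

Let $M_i\to X$ be as in Theorem \ref{main}, with $n\geq4$ and $\al_0=2$. Each argument in this section takes place within a bounded distance $R$ of the base points, and constants may depend on $R$ but not on $i$.

In such a region, Bishop-Gromov gives $\VolB(y,r)\geq vr^n$ for $r\leq1$ and some $v>0$, and Theorem \ref{contract} applies with uniform constants. By Theorem \ref{CC} and Lemma \ref{transfer}, $X$ is a finite-dimensional absolute neighbourhood retract (ANR). We also have continuous maps $\phi_i$ from $M_i$ to $X$ and $\psi_i$ from $X$ to $M_i$, defined on the region, that are inverse to each other up to small homotopies. Transferring loops by these maps, we can fix an integer $C\geq1$ and $r_0>0$ such that, for $r\leq r_0$:
\begin{itemize}
\item in $M_i$, each ball $\B(y,r)$ is contractible within $\B(y,Cr)$;
\item in $X$, each loop in $\B(z,r)$ is contractible within $\B(z,Cr)$.
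\end{itemize}
The following consequence is standard (cf.\ \cite{GPW90}).

\begin{lemma}\label{homology}
$X$ is a homology $n$-manifold. That is, $H_*(X,X\setminus\{z\})\cong H_*(\R^n,\R^n\setminus\{0\})$ for every $z\in X$.
\end{lemma}

\begin{proof}
Let $z_i=\psi_i(z)$ and $\rho_m=(2C)^{-m}r_0$ for $m\geq1$. Put
\[
A_m=H_j(X,X\setminus\Bc(z,\rho_m)),\qquad A^i_m=H_j(M_i,M_i\setminus\Bc(z_i,\rho_m)).
\]
The ball $\B(z_i,r_0)$ is orientable, being contractible in $M_i$. Duality therefore identifies $A^i_m$ with the \v Cech cohomology $\check H^{n-j}(\Bc(z_i,\rho_m))$. So the natural map $A^i_m\to A^i_{m+1}$ is zero for $j\neq n$, and is an isomorphism of infinite cyclic groups for $j=n$.

For given $m$ and large $i$, the maps $\psi_i$ and $\phi_i$ induce by excision a sequence
\[
A_m\to A^i_{m+1}\to A_{m+2}\to A^i_{m+3}\to\cdots\to A_{m+8},
\]
in which any two consecutive arrows compose to the natural map. If $j\neq n$, it follows that $A_m\to A_{m+4}$ is zero. If $j=n$, then $A_{m+2}\to A^i_{m+3}$ is onto and $A^i_{m+3}\to A_{m+4}$ is injective, and likewise two steps later. So the image of $A_{m+2}$ in $A_{m+4}$ is infinite cyclic, and it maps isomorphically onto the image of $A_{m+4}$ in $A_{m+6}$. The lemma follows on taking the direct limit in $m$.
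\end{proof}

We write $\dim_{\mathcal M}$ for upper Minkowski dimension. The next proposition is our second use of the Clearing-Out Lemma.

\begin{proposition}[Discs avoid small sets]\label{avoid}
Let $Z\subset X$ be compact, with $\dim_{\mathcal M}Z<n-2$. Then every continuous map $D^2\to X$ is a uniform limit of continuous maps into $X\setminus Z$.
\end{proposition}

\begin{proof}
We may assume that $Z\neq\emptyset$. We claim that for $j\in\{1,2\}$ and $r\leq r_0/2$, every continuous map $c:\partial D^j\to\B(z,r)\setminus Z$ extends to a continuous map $D^j\to\B(z,5Cr)\setminus Z$.

The claim implies the proposition. Indeed, $Z$ is nowhere dense, because balls in $X$ have Hausdorff dimension $n$. We can therefore triangulate $D^2$ finely, move the images of the vertices off $Z$, and use the claim to extend first over the edges and then over the triangles.

To prove the claim, let $k=n-2\geq2$, so that $\Ric_k\geq-k$ on $M_i$. Choose $a\in(0,k)$ such that, for all small $\ep$, the set $Z$ is covered by at most $\ep^{-a}$ balls of radius $\ep/2$ centred in $Z$. Choose $\beta\in(0,1-a/k)$, and put
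\[
T=\ep^{2\beta},\qquad\la=T/\ep^2,\qquad\delta=\min\{r,\,d(c(\partial D^j),Z)\}>0 .
\]
We will fix $\ep<\delta$ independently of $i$, and then take $i$ large.

Let $z_i=\psi_i(z)$. The map $\psi_i\circ c$ takes values in $\B(z_i,2r)$, so it extends to $c_i:D^j\to\B(z_i,2Cr)$. Let $Z_i$ be the closed $\ep/4$-neighbourhood of $\psi_i(Z)$, and put
\[
O_i=M_i\setminus\B(z_i,4Cr),\qquad K=Z_i\cup O_i .
\]
For large $i$, the set $Z_i$ is covered by at most $\ep^{-a}$ balls of radius $\ep$, and $c_i(\partial D^j)$ has distance at least $\delta/2$ from $K$. Also $c_i(D^j)$ has distance at least $\delta$ from $O_i$. By \eqref{tail},
\[
\la h_K\leq C'\la e^{-\delta^2/96T}\qquad\text{on }c_i(\partial D^j)\times[\ep^2,T].
\]
Applying \eqref{size} to $Z_i$, and \eqref{tail} to $O_i$ if it is nonempty, we get
\[
\la h_K\leq C'\ep^{\,k-a}T^{-k/2}+C'\la e^{-\delta^2/24T}\qquad\text{on }c_i(D^j)\times\{T\}.
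\]
Here $C'$ is independent of $\ep$ and $i$. Since $k-a-k\beta>0$, both right-hand sides tend to zero with $\ep$, as does $T\log(21\la)$.

We can thus fix $\ep$ so that part 3 of Lemma \ref{COL} applies for all large $i$. It extends $\psi_i\circ c$ to a map $D^j\to\B(z_i,4Cr)\setminus Z_i$. For large $i$, composing with $\phi_i$ gives a map into $\B(z,5Cr)$ that stays at distance at least $\ep/8$ from $Z$. Its boundary $\phi_i\circ\psi_i\circ c$ is joined to $c$ by a homotopy that is too small to meet $Z$ or to leave $\B(z,5Cr)$. This proves the claim.
\end{proof}

We would like to take $Z$ to be the image of another disc. Local contractibility lets us fill loops by repeated subdivision, in the spirit of \cite{Per94}, but on its own it gives no useful bound on the dimension of the filling. We get such a bound by using that $X$ is almost conical at all but boundedly many scales around each point.

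\begin{proposition}[Discs of small dimension]\label{thin}
Every continuous map $f:D^2\to X$ is a uniform limit of continuous maps whose images satisfy $\dim_{\mathcal M}<3$.
\end{proposition}

\begin{proof}
A \emph{subdivision} of a loop $c:\partial D^2\to X$ consists of a finite regular cell decomposition of $D^2$ and a continuous extension of $c$ to its $1$-skeleton. The boundaries of the $2$-cells are then new loops. We give each loop a base point on its image. Put
\[
C_2=C+2,\qquad C_3=800C_2,\qquad N=C_3+1 .
\]
Let $c$ be a loop with base point $x$ and length at most $\ell$, where $\ell$ is small, and put $\mu=\ell/(20N)$. Cut $c$ into $20N$ arcs of length at most $\mu$, with endpoints $c_p$. We describe two ways to subdivide $c$ into loops of length at most $\ell/N=20\mu$.

\medskip
\emph{The general subdivision.} This produces at most $A$ loops, all lying in $\B(x,(C+1)\ell)$, where $A$ is independent of $c$ and $\ell$.

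Take a maximal $\mu$-separated subset of $\B(x,C\ell)$. Its cardinality is bounded, by Bishop-Gromov. Let $\pi$ assign to each point of the ball a nearest point of this subset. Let $\mathcal K$ be the simplicial complex whose simplices are the sets of these points that have diameter at most $5\mu$. The points $\pi(c_p)$ form an edge loop in $\mathcal K$.

This edge loop is null-homotopic. To see this, contract $c$ within $\B(x,C\ell)$, and triangulate the disc so that the $c_p$ are images of vertices and each triangle has image of diameter at most $\mu$. Applying $\pi$ gives a simplicial map to $\mathcal K$. Its boundary is homotopic to our edge loop, because all vertices on one arc of $c$ are sent into one simplex.

Up to isomorphism there are only finitely many possible pairs consisting of $\mathcal K$ and the edge loop. The edge loop therefore bounds a simplicial disc with a bounded number of triangles. Realise the edges of this disc by minimising geodesics, and join each $c_p$ to $\pi(c_p)$ by a minimising geodesic. Every resulting loop has length at most $15\mu$.

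\medskip
\emph{The conical subdivision.} Say that $z$ is \emph{conical at scale $\ell$} if there is a correspondence of distortion at most $\mu$ between $\Bc(z,2C_2\ell)$ and the closed ball of the same radius about the vertex of a metric cone, under which $z$ corresponds to the vertex. Suppose that some $z\in\Bc(x,C_2\ell)$ has this property. Then we can subdivide $c$ into at most $C_3N^2$ loops, all lying in $\B(x,4C_2\ell)$.

To do so, let $y_p$ be points of the cone corresponding to $c_p$, and let $J=40C_2N$. For $0\leq q\leq J$, choose $c_{p,q}\in X$ corresponding to the rescaled point $\frac qJy_p$, with $c_{p,J}=c_p$ and $c_{p,0}=z$. Then
\[
d(c_{p,q},c_{p+1,q})\leq3\mu,\qquad d(c_{p,q},c_{p,q+1})\leq2\mu .
\]
Join neighbouring points by minimising geodesics, keeping the arcs of $c$ when $q=J$. This gives $20NJ=C_3N^2$ loops of length at most $10\mu$.

\medskip
\emph{Iteration.} Let $\ell_0$ be small, and put $\ell_m=N^{-m}\ell_0$. Triangulate $D^2$ so that the image under $f$ of each triangle has diameter at most $\ell_0/3$, and replace $f$ on the edges by minimising geodesics. This gives $n_0$ loops of generation $0$, each of length at most $\ell_0$. Inductively, subdivide each loop of generation $m$, with $\ell=\ell_m$, to obtain the loops of generation $m+1$. Use the conical subdivision whenever it is available. Otherwise use the general one, and call the loop \emph{bad}. All descendants of a loop of generation $m$ lie within $8C_2\ell_m$ of its base point.

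Consider a chain of loops of generations $0,\ldots,m$, each obtained by subdividing the previous one. Let $z$ be the base point of the last. If the loop of generation $j<m$ is bad, then its base point is within distance
\[
(C+1)\ell_j+8C_2\ell_{j+1}\leq C_2\ell_j
\]
of $z$. Hence $z$ is not conical at scale $\ell_j$. By Theorem \ref{CC}, this happens for at most $b$ values of $j$, where $b$ is independent of $z$ and $m$. It follows that the number of loops of generation $m$ is at most $n_0A^b(C_3N^2)^m$.

Define $f_m:D^2\to X$ by contracting each loop of generation $m$ within distance $C\ell_m$ of its base point. On a cell of generation $m$, all the maps $f_{m'}$ with $m'\geq m$ take values within $9C_2\ell_m$ of the base point. So $f_m$ converges uniformly to a continuous map $f_\infty$, which is within $10C_2\ell_0$ of $f$. For every $m$, the image of $f_\infty$ is covered by $n_0A^b(C_3N^2)^m$ closed balls of radius $9C_2\ell_0N^{-m}$. Therefore
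\[
\dim_{\mathcal M}f_\infty(D^2)\leq2+\frac{\log C_3}{\log N}<3 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{homology} and Theorem \ref{CC}, $X$ is a connected, finite-dimensional ANR homology $n$-manifold containing an open subset homeomorphic to $\R^n$.

Suppose that $n\geq5$, and let $f_1,f_2:D^2\to X$ be continuous. By Proposition \ref{thin}, we can approximate $f_1$ by a map whose image $Z$ has $\dim_{\mathcal M}Z<3\leq n-2$. By Proposition \ref{avoid}, we can approximate $f_2$ by a map that misses $Z$. Thus $X$ has the disjoint discs property, and is a manifold by part 1 of Theorem \ref{topology}.

If $X$ is compact, then for large $i$ the manifolds $M_i$ are closed, with uniformly bounded diameter. The maps $\phi_i:M_i\to X$ are then globally defined. They are $\delta_i$-equivalences and $\delta_i$-Gromov-Hausdorff approximations for some $\delta_i\to0$. Part 3 of Theorem \ref{topology} provides homeomorphisms whose distance from $\phi_i$ tends to zero.

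Finally, suppose that $n=4$. Every path in $X$ can be approximated by a piecewise geodesic path, whose image has $\dim_{\mathcal M}\leq1<n-2$. By Proposition \ref{avoid}, $X$ has the disjoint arc-disc property. By parts 2 and 1 of Theorem \ref{topology}, the ANR homology $5$-manifold $X\times\R$ is a manifold.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
By Bishop-Gromov, the class is precompact and all unit balls have a uniform lower volume bound. For $n\geq5$, Theorem \ref{main} rules out an infinite sequence of pairwise non-homeomorphic members. A closed topological manifold of dimension at least five carries only finitely many smooth structures up to diffeomorphism \cite{KS77}. For $n=4$, combine Theorem \ref{contract} with part 4 of Theorem \ref{topology}.
\end{proof}

\appendix
\section{Appendix - Supporting Results}\label{app}

The following form of the Li-Yau estimate results from combining \cite{LY86} with Bishop-Gromov.

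\begin{theorem}[Heat kernel bounds]
Suppose that $\Ric\geq-(n-1)\ka$ and $\ka s\leq1$. Then $p_s(x,y)=p_s(y,x)$ has unit mass in each variable, and for some $C=C(n)$,
\begin{align}
p_s(x,y)&\leq\frac C{\VolB(y,\sqrt s)}\,e^{-d(x,y)^2/5s},\label{LY}\\
\int_{M\setminus\B(x,\rho)}p_s(x,y)\,dy&\leq Ce^{-\rho^2/6s}.\label{LYtail}
\end{align}
\end{theorem}

\begin{lemma}[Morse theory with boundary; see e.g.\ \cite{Lau11}]\label{morse}
Let $f$ be a smooth function without critical points on a manifold $Y$ with boundary. Suppose that $f^{-1}[a,b]$ is compact and contains exactly one critical point $p$ of $f|_{\partial Y}$, which is nondegenerate of index $m$, with $a<f(p)<b$. If $\nabla f(p)$ points into $Y$, then $\{f\leq b\}$ is obtained up to homotopy from $\{f\leq a\}$ by attaching an $m$-cell. Otherwise the inclusion $\{f\leq a\}\subset\{f\leq b\}$ is a homotopy equivalence.
\end{lemma}

\begin{theorem}[Cheeger-Colding \cite{CC96,CC97}]\label{CC}
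Let $(X,x_\infty)$ be a pointed limit of $n$-manifolds with $\Ric\geq-(n-1)$ and $\VolB(x_i,1)\geq v_0$.
\begin{enumerate}
\item Every ball in $X$ has Hausdorff dimension $n$, and $X$ has an open subset homeomorphic to $\R^n$.
\item Given $R,\eta>0$ and $N\geq2$, there is $b$ with the following property. Let $z\in\B(x_\infty,R)$, $\rho_0\leq1$ and $\rho_m=N^{-m}\rho_0$. For all but at most $b$ integers $m\geq0$, the ball $\Bc(z,\rho_m)$ is within pointed Gromov-Hausdorff distance $\eta\rho_m$ of the closed ball of radius $\rho_m$ about the vertex of some metric cone.
\end{enumerate}
\end{theorem}

\noindent
Part 2 combines the fact that almost volume cones are almost metric cones with the monotonicity of the volume ratio; see also \cite{CN13}.

\begin{lemma}[Limits of locally contractible spaces; \cite{Pet90}, see also \cite{GPW90}]\label{transfer}
Let pointed Riemannian $n$-manifolds $(M_i,x_i)$ converge, within a common metric space, to a complete space $(X,x_\infty)$ of topological dimension at most $n$. Suppose that for each $R$ there are $C$ and $r_0>0$ such that $\B(y,r)$ is contractible within $\B(y,Cr)$ for all $i$, all $y\in\B(x_i,R)$ and all $r\leq r_0$. Then $X$ is an ANR. Moreover, for each $R$ and all large $i$ there are continuous maps
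\[
\phi_i:\B(x_i,2R)\to X,\qquad\psi_i:\B(x_\infty,2R)\to M_i
\]
that move points by at most $\delta_i$, where $\delta_i\to0$. On the balls of radius $R$, the maps $\psi_i\circ\phi_i$ and $\phi_i\circ\psi_i$ are homotopic to the inclusions through homotopies that move points by at most $\delta_i$.
\end{lemma}

\noindent
The references treat compact spaces. The maps and homotopies are built by extending over small simplices one skeleton at a time, so the construction is the same on bounded regions.

A space has the \emph{disjoint discs property} if any two maps of $D^2$ into it can be uniformly approximated by maps with disjoint images. The \emph{disjoint arc-disc property} is defined in the same way for a map of $D^1$ and a map of $D^2$. A map $\phi:M\to X$ is a \emph{$\delta$-equivalence} if it has a homotopy inverse for which the tracks of both homotopies have diameter less than $\delta$ when measured in $X$. Below, ANRs are locally compact, separable and metrisable.

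\begin{theorem}[Results from geometric topology]\label{topology}\mbox{}
\begin{enumerate}
\item \emph{(Edwards, Quinn \cite{Edw80,Qui87}; see also \cite{Dav86}.)} Let $X$ be a connected, finite-dimensional ANR homology $n$-manifold, $n\geq5$, with an open subset homeomorphic to $\R^n$. If $X$ has the disjoint discs property, then it is a topological manifold.
\item \emph{(Daverman \cite{Dav81}.)} If an ANR $X$ has the disjoint arc-disc property, then $X\times\R$ has the disjoint discs property.
\item \emph{(Chapman-Ferry \cite{CF79}.)} Let $X$ be a closed topological $n$-manifold with a metric, $n\geq5$. For each $\ep>0$ there is $\delta>0$ such that every $\delta$-equivalence from a closed $n$-manifold to $X$ is $\ep$-close to a homeomorphism.
\item \emph{(Grove-Petersen-Wu \cite{GPW90}, Ferry \cite{Fer94}.)} Let $n\geq4$, $C\geq1$ and $r_0>0$. Consider a Gromov-Hausdorff precompact class of closed Riemannian $n$-manifolds in which every ball $\B(x,r)$ with $r\leq r_0$ is contractible within $\B(x,Cr)$. Then the class contains only finitely many homeomorphism types.
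\end{enumerate}
\end{theorem}

\noindent
In part 1, the Euclidean open subset makes Quinn's locally defined obstruction vanish. Thus $X$ has a cell-like resolution, and Edwards' theorem applies.

\end{document}
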